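\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.05in]{geometry}

\def\psl{\mathrm{PSL}(2,\mathbb{R})}
\def\SL{\mathrm{SL}(2,\mathbb{R})}
\def\fund{\pi_1(\Sigma)}
\def\mcg{\mathrm{Mod}(\Sigma)}
\def\Mns{\mathcal{M}^s_n(\Sigma)}
\def\HH{\mathbb{H}^2}
\def\RR{\mathbb{R}}
\def\BB{\mathbb{B}}
\def\cO{\mathcal{O}}
\def\cZ{\mathcal{Z}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sys}{sys}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\textbf{On the classification of totally hyperbolic type-preserving representations}}
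\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all type-preserving representations $\phi:\fund\to\psl$ of a punctured surface group that send every non-peripheral simple closed curve to a hyperbolic element. Such a representation is Fuchsian or lies in one of the $2p$ components found by Ryu, and within those components we say exactly which representations occur. This settles Bowditch's question for punctured surfaces in every relative Euler class and sign. We also show that each non-Fuchsian example determines a hyperbolic structure on the surface with one puncture filled in. It follows that the mapping class group is not ergodic on Ryu's components unless $\Sigma=\Sigma_{0,4}$.
\end{abstract}

\section{Introduction}

Let $\Sigma=\Sigma_{g,p}$ be an oriented surface of genus $g$ with $p\geqslant1$ punctures and $\chi(\Sigma)<0$. A representation $\phi:\fund\to\psl$ is \emph{type-preserving} if the loop around each puncture has parabolic image. It has two basic invariants. The \emph{relative Euler class} is an integer with $|e(\phi)|\leqslant-\chi(\Sigma)$, and equality characterizes the Fuchsian representations. The \emph{sign} $s(\phi)\in\{\pm1\}^p$ records which of the two parabolic conjugacy classes appears at each puncture. We write $p_\pm(s)$ for the number of entries of $s$ equal to $\pm1$, and $\Mns$ for the space of conjugacy classes of non-elementary type-preserving representations with invariants $n$ and $s$. Ryu and Yang \cite{RY} showed that $\Mns$ is a component of the relative character variety when
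\begin{equation}\label{eq_MW}
\chi(\Sigma)+p_+(s)\leqslant n\leqslant-\chi(\Sigma)-p_-(s).
\end{equation}

\begin{definition}
A representation is \emph{totally hyperbolic} if the image of each non-peripheral simple closed curve is hyperbolic.
\end{definition}

Fuchsian representations have this property, and Bowditch asked whether it characterizes them.

\begin{question}\cite[Question C]{bowditch}
Is every totally hyperbolic non-elementary type-preserving representation Fuchsian?
\end{question}

The question is tied to Goldman's conjecture \cite{goldman_conjecture} that the (pure) mapping class group $\mcg$ is ergodic, for the symplectic measure, on each non-Fuchsian component. For closed surfaces the link is due to March\'e and Wolff \cite{MW}, who also answered the question affirmatively in genus two. Recently Lin \cite{lin} did so for closed surfaces in Euler class zero, and Wan \cite{wan} for almost every representation with $0<|e|\leqslant g-1$. For punctured surfaces with $g\geqslant2$, Joshi and Ryu \cite[Theorem 1.1]{JR} proved that if both inequalities in \eqref{eq_MW} are strict, then $\mcg$ is ergodic on the set of classes in $\Mns$ that are not totally hyperbolic. They left open whether this set has full measure, and what happens when an inequality is not strict.

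For punctured surfaces the answer to the question is yes when $\chi(\Sigma)=-1$, but no in general. Yang \cite{yang} treated $\Sigma_{0,4}$ and found the first counterexamples. Ryu \cite{ryu} then found counterexamples whenever $\chi(\Sigma)\leqslant-2$. Call a pair $(n,s)$, or a representation with these invariants, \emph{exceptional} if
\[
n=-\chi(\Sigma)-1\text{ and }p_-(s)=1,\qquad\text{or}\qquad n=\chi(\Sigma)+1\text{ and }p_+(s)=1 .
\]
The \emph{exceptional puncture} is the negative one in the first case and the positive one in the second. Ryu's theorem states that for exceptional $(n,s)$, almost every class in $\Mns$ is totally hyperbolic.

Our main result shows that no other component contains a counterexample, and replaces ``almost every'' by an exact condition.

\begin{theorem}\label{thm_main}
Let $\Sigma=\Sigma_{g,p}$ with $\chi(\Sigma)\leqslant-2$ and $p\geqslant1$. A type-preserving representation $\phi:\fund\to\psl$ is totally hyperbolic if and only if one of the following holds:
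\begin{enumerate}[(1)]
\item $\phi$ is Fuchsian;
\item $\phi$ is exceptional, and its restriction to each twice-punctured disc containing the exceptional puncture is non-abelian.
\end{enumerate}
\end{theorem}

\begin{remark}
No genericity is assumed. If $(n,s)$ is neither Fuchsian nor exceptional, then \emph{every} representation with these invariants sends a non-peripheral simple closed curve to a non-hyperbolic element. If $p=1$, then \emph{every} exceptional representation is totally hyperbolic.
\end{remark}

For the non-Fuchsian examples we also find the sharp lower bound on the traces of simple closed curves.

\begin{theorem}\label{thm_lengths}
Let $\phi$ be as in Theorem \ref{thm_main}(2), and let $\overline\Sigma$ be $\Sigma$ with the exceptional puncture filled in. There is a Fuchsian type-preserving representation $\overline\phi$ of $\pi_1(\overline\Sigma)$ such that, for each non-peripheral simple closed curve $\overline\gamma$ on $\overline\Sigma$,
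\[
|\tr\overline\phi(\overline\gamma)|=\inf_\gamma|\tr\phi(\gamma)|,
\]
where $\gamma$ runs over the simple closed curves on $\Sigma$ that are isotopic to $\overline\gamma$ in $\overline\Sigma$.
\end{theorem}

These theorems prove Goldman's conjecture on some components and disprove it on others. Part (1) below relies on the theorem of Joshi and Ryu.

\begin{corollary}\label{cor_ergodic}
Let $\Sigma=\Sigma_{g,p}$ with $\chi(\Sigma)\leqslant-2$ and $p\geqslant1$.
\begin{enumerate}[(1)]
\item If $g\geqslant2$ and both inequalities in \eqref{eq_MW} are strict, then $\mcg$ is ergodic on $\Mns$.
\item If $(n,s)$ is exceptional and $\Sigma\neq\Sigma_{0,4}$, then $\mcg$ is not ergodic on $\Mns$.
\end{enumerate}
\end{corollary}

The exclusion of $\Sigma_{0,4}$ is necessary by \cite{yang}. We do not decide ergodicity on the remaining components, nor Bowditch's question for closed surfaces.

The proofs study the closure of the mapping class group orbit of $\phi$, and ask whether a puncture can have trivial holonomy there. Several tools have earlier sources. We build cone metrics from polygons, as Mathews does in \cite{mathews}, and find the polygons by a shortening argument in the spirit of Nielsen and Zieschang \cite{zieschang}. For closed surfaces, Lin \cite{lin} obtained branched structures from total hyperbolicity by a different method, using harmonic maps. The approximation of twist flows by Dehn twists goes back to Goldman \cite{goldman_ergodic}, and the study of traces along the Farey tree to Bowditch \cite{bowditch}.

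\section{Preliminary}\label{prelim}

Subsurfaces are connected and $\pi_1$-injective, and a \emph{hole} is a puncture or a boundary curve. We use the same letter for a puncture and a loop around it. \emph{Standard generators} of a planar surface are disjoint simple loops $d_1,\dots,d_m$, one around each hole, with $d_1\cdots d_m=1$. Any two of them are holes of a pair of pants whose third hole is their product.

A representation \emph{kills} a curve or a puncture if it sends it to the identity. It is \emph{reducible} if it fixes a point of $\partial\HH$, and \emph{admissible} if it sends no simple closed curve, peripheral or not, to an elliptic element. Admissibility is a closed condition. An irreducible admissible representation is Zariski dense. Indeed, its image is generated by non-elliptic elements, so it can neither fix a point of $\HH$ nor preserve a pair of points of $\partial\HH$.

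\subsection{The relative Euler classes}

The universal cover of $\psl$ acts on the universal cover $\RR$ of $\partial\HH$, with its center acting by integer translations. Let $\rot$ be the translation number. We identify a non-elliptic element of $\psl$ with its lift $A\in\SL$ of trace at least $2$, and write $\widetilde A$ for its lift with fixed points in $\RR$. Thus $|\widetilde Ax-x|<1$ for all $x$.

Let $N$ be a surface with $\pi_1(N)=\langle a_i,b_i,d_j\mid\prod[a_i,b_i]\,d_1\cdots d_m\rangle$ and $m\geqslant1$. A representation $\rho$ of this free group lifts to a homomorphism $\widetilde\rho$ into the universal cover, and we set
\[
e(\rho)=-\sum_j\rot\widetilde\rho(d_j).
\]
This is independent of the lift. If no $\rho(d_j)$ is elliptic, it is the integer-valued relative Euler class of \cite{goldman,ryu}. For a pair of pants with non-elliptic standard generators $A,B,C$, the product $\widetilde A\widetilde B\widetilde C$ is the translation by $e(\rho)$.

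By its definition, $e$ is continuous and is additive under cutting along disjoint simple closed curves. It vanishes on reducible representations, and is unchanged when a killed puncture is filled in. Conjugation by a reflection of $\HH$ reverses both $e$ and $s$. We write $e(N)$ for $e(\rho|_{\pi_1(N)})$ when $\rho$ is clear.

\begin{theorem}\label{thm_max}\cite{goldman}, \cite[Theorems 1, 3 and 12]{BIW}
If $\chi(N)<0$, then $|e(\rho)|\leqslant-\chi(N)$. Equality holds if and only if $\rho$ is the holonomy of a complete hyperbolic metric on the interior of $N$. The same is true of the Euler class when $N$ is closed.
\end{theorem}

\subsection{The signs}

Let $\omega$ be the determinant form on $\RR^2$, and put $U_v(x)=x+\omega(v,x)v$. For $v\neq0$, the elements $U_v$ are the positive parabolics and the elements $U_v^{-1}$ are the negative ones. We have $MU_vM^{-1}=U_{Mv}$ for $M\in\SL$. With $q_A(v)=\omega(Av,v)$,
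\begin{equation}\label{eq_trace}
\tr(AU_v^{\pm1})=\tr A\mp q_A(v),\qquad \tr(U_vU_w^{\pm1})=2\mp\omega(v,w)^2 .
\end{equation}
If $A$ is non-elliptic and $x\in\RR$ lies over the line $[v]\in\partial\HH$, then $q_A(v)$ has the sign of $\widetilde Ax-x$. If $\lambda=\omega(v,w)\neq0$, then in the basis $(v,w)$,
\begin{equation}\label{eq_disc}
U_vU_w^{-1}=\begin{bmatrix}1+\lambda^2&\lambda\\ \lambda&1\end{bmatrix}=\mathrm I+\lambda J+O(\lambda^2),\qquad J=\begin{bmatrix}0&1\\1&0\end{bmatrix}.
\end{equation}

\subsection{Pushing maps and cone structures}\label{push}

Let $c$ be a puncture of $N$, and let $\overline N$ be $N$ with $c$ filled in. For $w\in\pi_1(\overline N)$, pushing the puncture around a loop gives a homeomorphism $f_w$ of $N$ that induces the identity on $\pi_1(\overline N)$ and conjugates $c$ by a lift $\hat w$ of $w$. Let $\rho$ vary in a compact set, with $\rho(c)=U_v^{\pm1}$. For each fixed $\gamma\in\pi_1(N)$,
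\begin{equation}\label{eq_push}
\rho(f_w(c))=U_{\rho(\hat w)v}^{\pm1},\qquad \rho(f_w(\gamma))=\rho(\gamma)+O(|v|^2),
\end{equation}
because $f_w(\gamma)\gamma^{-1}$ is a product of conjugates of $c^{\pm1}$.

Next suppose that $\psi$ kills a non-peripheral separating curve $\gamma$ with sides $\Sigma_1,\Sigma_2$, and put the base point on $\gamma$. A pair of pants in $\Sigma_i$ adjacent to $\gamma$ has its two other standard generators sent to a pair $A,A^{-1}$. Let $\cS_i$ be the set of elements $A^{\pm1}$ that arise. This set generates $\psi(\pi_1(\Sigma_i))$. It is invariant under conjugation by that group, as one sees by pushing the hole $\gamma$ around $\Sigma_i$. For $A\in\cS_1$ and $B\in\cS_2$, the two pairs of pants form a four-holed sphere, in which $AB$ and $AB^{-1}$ are both images of simple closed curves.

A \emph{cone structure} on $\Sigma$ is a complete hyperbolic metric with a cusp at each puncture, smooth except possibly at the base point $*$, where the angle is a multiple of $2\pi$. Its holonomy is type-preserving. All its punctures have the same sign, determined by the orientation of the developing map.

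\begin{lemma}\label{lem_area}
Let $N$ be a subsurface of a cone structure with positive punctures and admissible holonomy. Then $|\area(N)-2\pi e(N)|\leqslant\operatorname{length}(\partial N)$.
\end{lemma}

\begin{proof}
Pull back $T\HH$ and its connection by the developing map. The curvature is the area form up to sign, and the unit circle bundle is the flat $\partial\HH$-bundle of the holonomy. Cut off the cusps along very short horocycles. Along each boundary curve, take the unit vectors pointing to a fixed point of its holonomy. The obstruction to extending these sections is $e(N)$ \cite[Section 3]{goldman}. Their covariant derivative has norm at most $1$, since it is $dx/y$ when the fixed point is $\infty$. Stokes' theorem gives the inequality up to the sign of $e(N)$. That sign depends only on the orientation of the developing map, so it is the same as for a Fuchsian representation with positive punctures, where $e>0$.
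\end{proof}

\section{Proof of the main results}\label{results}

From now on $\chi(\Sigma)\leqslant-2$. For a totally hyperbolic type-preserving $\phi$, let $\cO$ be the set of $\psl$-conjugates of the representations $\phi\circ f$, where $f$ is an orientation-preserving homeomorphism fixing $*$ and each puncture. Let $\cZ$ be the closure of $\cO$ in $\mathrm{Hom}(\fund,\psl)$. Each $\psi\in\cZ$ is admissible and has $e(\psi)=e(\phi)$. At each puncture it is trivial, or parabolic with the sign given by $s(\phi)$.

Theorem \ref{thm_main} is the combination of the next three propositions.

\begin{proposition}\label{prop_exc}
Let $\phi$ be any exceptional representation, with exceptional puncture $c$. Each pair of pants having $c$ as a hole has $e=0$, and $\phi$ is Fuchsian on the components of its complement. A non-peripheral simple closed curve has non-hyperbolic image if and only if it bounds a twice-punctured disc that contains $c$ and has abelian image.
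\end{proposition}

\begin{proposition}\label{prop_kill}
If some element of $\cZ$ kills a puncture $c$, then $\phi$ is exceptional and $c$ is its exceptional puncture.
\end{proposition}

\begin{proposition}\label{prop_nokill}
If no element of $\cZ$ kills a puncture, then $\phi$ is Fuchsian.
\end{proposition}

They are proved in Subsections \ref{pf_exc}--\ref{pf_nokill}. Subsections \ref{pf_lengths} and \ref{pf_cor} contain the proofs of Theorem \ref{thm_lengths} and Corollary \ref{cor_ergodic}. We pass to subsequences freely.

\subsection{Proof of Proposition \ref{prop_exc}: the exceptional components}\label{pf_exc}

The argument refines the Euler class count in \cite[Section 3.3]{ryu}.

\begin{proof}[Proof of Proposition \ref{prop_exc}]
After a reflection, $c$ is negative. Let $Q$ be a pair of pants with standard generators $\alpha,\beta,c$, and let $P=\phi(c)$. Since $\widetilde Px\leqslant x$ for all $x$,
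\[
e(Q)=\rot\big(\widetilde\phi(\beta)\widetilde P\big)-\rot\widetilde\phi(\beta)\leqslant0 .
\]
As $e(\phi)=-\chi(\Sigma\setminus Q)$, Theorem \ref{thm_max} forces $e(Q)=0$ and $e(N)=-\chi(N)$ for each component $N$ of $\Sigma\setminus Q$. In particular, the non-peripheral curves of $N$ have hyperbolic image.

Let $\gamma$ be a non-peripheral simple closed curve, and let $X$ be the component of $\Sigma\setminus\gamma$ containing $c$. If $X$ is a pair of pants, it is a twice-punctured disc, because $\chi(\Sigma)\leqslant-2$. Then $|\tr\phi(\gamma)|=2+\omega(v,w)^2$ by \eqref{eq_trace}, which equals $2$ exactly when the two parabolics commute.

Otherwise $X$ contains a pair of pants $Q$ as above with no hole isotopic to $\gamma$. If $X$ has genus, take $Q$ bounded by two curves that are non-separating in $X$. If $X$ is planar, take a disc containing $c$ and another puncture. So $\phi(\gamma)$ is hyperbolic.
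\end{proof}

\subsection{Proof of Proposition \ref{prop_kill}: limits that kill a puncture}\label{pf_kill}

We need two lemmas. Call a subsurface \emph{large} if it contains a one-holed torus or two punctures of the same sign. The torus case of the first lemma is due to Goldman \cite{goldman_torus}.

\begin{lemma}\label{lem_large}
Let $T\subset\Sigma$ be a one-holed torus, or a disc with two punctures of the same sign. If $\rho\in\cO$ sends a basis of $\pi_1(T)$ to $A,B$, then $|\tr[A,B]-2|>4$. Hence any limit of restrictions of elements of $\cO$ to a large subsurface is irreducible.
\end{lemma}

\begin{proof}
The boundary of $T$ is non-peripheral, so its image is hyperbolic. For the disc, \eqref{eq_trace} gives $|\omega(v,w)|>2$, and $\tr[U_v,U_w]=2+\omega(v,w)^4>18$.

For the torus, let $K=\tr[A,B]=x^2+y^2+z^2-xyz-2$, where $x,y,z$ are the traces of $A,B,AB$. It suffices to rule out $2<K\leqslant18$. In that range every basis has $xyz>0$, since $|x|,|y|,|z|>2$. So we may assume $2<x\leqslant y\leqslant z$. A change of basis replaces $z$ by $z'=xy-z$, which again exceeds $2$, and
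\[
(y-z)(y-z')=-(x-2)(y^2-x-2)-(K-2)\leqslant-(K-2).
\]
Thus $z-z'\geqslant2\sqrt{K-2}$. Repeating this lowers $x+y+z$ without bound, which is absurd.
\end{proof}

The second lemma is the source of elliptic curves. It says that a positive puncture can shrink to the identity only on a negatively oriented background.

\begin{lemma}\label{lem_local}
Let $N$ be a surface with a puncture $c$. Let $\rho_k$ be admissible representations of $\pi_1(N)$ with $\rho_k(c)$ positive parabolic, converging to a representation $\psi$ that kills $c$. Then $e(\psi)\leqslant0$. If $\psi$ is irreducible, then each pair of pants $Q\subset\overline N$ satisfies one of the following for $\psi$:
\begin{enumerate}[(1)]
\item $e(Q)=-1$;
\item $e(Q)=0$, and the standard generators of $Q$ that are not killed all have the same fixed points in $\partial\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\psi$ is reducible then $e(\psi)=0$. Otherwise $\overline N$ has a pants decomposition, so it is enough to prove the alternative. Isotope $Q$ to contain the puncture. This gives a four-holed sphere in $N$ with standard generators $\alpha,\delta,c,\beta$, where $\delta$ represents any chosen generator of $Q$. Let $A,D,B$ be the $\psi$-images of $\alpha,\delta,\beta$. Suppose $D\neq\mathrm I$, and let $u$ be a unit eigenvector of $D$. We claim that
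\begin{equation}\label{eq_sign}
q_A(u)\leqslant0\quad\text{and}\quad q_B(u)\leqslant0 .
\end{equation}
Granting this, for $x\in\RR$ over $[u]$ we have $x+e(Q)=\widetilde B\widetilde A\widetilde Dx=\widetilde B\widetilde Ax\leqslant\widetilde Bx\leqslant x$. Equality forces $A$ and $B$ to fix $[u]$. As $\delta$ and $u$ were arbitrary, the alternative follows.

We prove \eqref{eq_sign} for $A$; the proof for $B$ is identical. It suffices to show that the closed symmetric set
\[
\Lambda=\{t\in\RR:|\tr A-t^2q_A(u)|\geqslant2\}
\]
is all of $\RR$. Write $\rho_k(c)=U_{v_k}$, $A_k=\rho_k(\alpha)$ and $D_k=\rho_k(\delta c)$. Then $v_k\to0$ and $D_k\to D$, and we may assume $v_k/|v_k|\to y$. The curve $\alpha(\delta c)^jc(\delta c)^{-j}$ is simple, being a Dehn twist of $\alpha c$. Its trace under $\rho_k$ is $\tr A_k-q_{A_k}(D_k^jv_k)$. Hence $t\in\Lambda$ whenever $tu$ is a subsequential limit of vectors $D_k^{j_k}v_k$.

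By \eqref{eq_push}, the same applies to each pushed sequence $\rho_k\circ f_w$. It has the same limit $\psi$, with the direction $y$ replaced by $\psi(w)y$. Let $\Gamma\subset\SL$ be the preimage of the image of $\psi$. It is Zariski dense.

\smallskip
\emph{Case 1: $D$ is parabolic.} After a push, $y$ is not parallel to $u$. For large $k$, the vector $v_k$ is then not an eigenvector of the non-elliptic matrix $D_k$, so $|D_k^jv_k|\to\infty$ as $j\to\infty$. Given $t>0$, let $j_k\geqslant0$ be least with $|D_k^{j_k}v_k|\geqslant t$, and let $u'$ be a limit of these vectors. Since $q_{D_k}$ is $D_k$-invariant, $q_D(u')=\lim q_{D_k}(v_k)=0$. So $u'$ is parallel to $u$, and $t\leqslant|u'|=|D^{-1}u'|\leqslant t$. Thus $t\in\Lambda$.

\smallskip
\emph{Case 2: $D$ is hyperbolic.} Conjugate and rescale $u$ so that $D=\operatorname{diag}(\mu,\mu^{-1})$ and $u=(1,0)$. We may assume $\mu>1$, using negative powers otherwise. Let $\mu_k\to\mu$ be an eigenvalue of $D_k$, and choose $j_k=O(\log(1/|v_k|))$ with $|v_k|\mu_k^{j_k}\to\tau>0$. A fixed push changes $\mu_k$ by $O(|v_k|^2)$, so it does not change this limit. For the sequence $\rho_k\circ f_w$, the vectors $D_k^{j_k}v_k$ therefore tend to $\pm\tau(\psi(w)y)_1u$. Hence $\Lambda\supset\tau\Lambda_0$, where $\Lambda_0$ is the closure of $\{(Wy)_1:W\in\Gamma\}$.

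We show $\Lambda_0=\RR$ by the usual argument for non-arithmeticity of length spectra (compare \cite{dalbo}). By irreducibility $\Lambda_0\neq\{0\}$. For $V,W\in\Gamma$ we have $(D^{-j}VD^jWy)_1\to V_{11}(Wy)_1$. So $\Lambda_0$ is stable under multiplication by the upper left entry of any element of $\Gamma$, and in particular by $-1$ and $\mu^{\pm1}$. Choose $V\in\Gamma$ with no zero entry. The numbers
\[
(D^{-j}VD^jV)_{11}=V_{11}^2+\mu^{-2j}V_{12}V_{21}\qquad(j\gg0)
\]
give infinitely many points of the circle group $\RR_{>0}/\mu^{\mathbb Z}$, so they generate a dense subsemigroup. Therefore $\Lambda_0=\RR$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_kill}]
Let $\psi\in\cZ$ kill $c$. After a reflection, $c$ is positive. By Lemma \ref{lem_large}, a killed puncture shares its sign with no other puncture. So all other punctures are negative, and it remains to prove $e(\psi)=\chi(\Sigma)+1=\chi(\overline\Sigma)$, where $\overline\Sigma$ is $\Sigma$ with $c$ filled in. Since $\Sigma$ is large, $\psi$ is irreducible and Lemma \ref{lem_local} applies.

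\smallskip
\emph{Step 1: each one-holed torus $T$ has $e(T)=-1$.} Cutting $T$ gives a pair of pants with two generators $A$ and $BA^{-1}B^{-1}$, which are non-trivial by Lemma \ref{lem_large}. If they had the same fixed points, the non-elliptic element $B$ would fix these points too, contrary to Lemma \ref{lem_large}.

\smallskip
\emph{Step 2: $\psi$ kills no homotopically non-trivial simple closed curve of $\overline\Sigma$.} A non-separating curve is not killed, by Lemma \ref{lem_large}. If a second puncture were killed, it would be the only negative one, so $p=2$ and $g\geqslant1$. The mirror image of Step 1 at that puncture would then give $e(T)=+1$, a contradiction.

Suppose that a non-peripheral separating curve $\gamma$ is killed. Both its sides are large, so there are non-trivial $A\in\cS_1$ and $B\in\cS_2$ with different fixed point sets. Consider the four-holed sphere of Subsection \ref{push}. Cutting it along $\gamma$ shows that it has $e=0$. It also splits into two pairs of pants that each have generators $A^{\pm1}$ and $B^{\pm1}$. By Lemma \ref{lem_local} it then has $e=-2$, a contradiction.

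\smallskip
\emph{Step 3: the Euler class.} Choose a pants decomposition of $\overline\Sigma$ with a member that has $e=-1$. If $g\geqslant1$, Step 1 provides such a member. If $g=0$, a twice-punctured disc is one, by Lemmas \ref{lem_large} and \ref{lem_local}.

If some member has $e=0$, then two adjacent members have $e=-1$ and $e=0$. They form a four-holed sphere with standard generators sent to $A_1,\dots,A_4$. Here $\langle A_1,A_2\rangle$ has $e=-1$, and $A_3$, $A_4$, $A_1A_2$ have the same fixed points by Step 2 and Lemma \ref{lem_local}. By additivity, one of the pairs of pants $\langle A_2,A_3\rangle$ and $\langle A_4,A_1\rangle$ has $e=0$. So $A_2$ or $A_1$ has the same fixed points as $A_1A_2$. Then $\langle A_1,A_2\rangle$ is reducible, which contradicts $e=-1$. Hence all members have $e=-1$, and $e(\psi)=\chi(\overline\Sigma)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_nokill}: shortest polygons}\label{pf_nokill}

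Throughout this subsection, no element of $\cZ$ kills a puncture. Lemma \ref{lem_twist} excludes two further degenerations, and Lemma \ref{lem_polygon} then produces cone structures.

\begin{lemma}\label{lem_twist}
Let $\psi\in\cZ$.
\begin{enumerate}[(1)]
\item $\psi$ is irreducible on each twice-punctured disc.
\item If $\psi$ kills a non-peripheral separating curve $\gamma$, then both sides $\Sigma_1,\Sigma_2$ are large, and neither group $\psi(\pi_1(\Sigma_i))$ has limit set $\partial\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho_k\in\cO$ converge to $\psi$.

(1) Suppose not. By Lemma \ref{lem_large} the two punctures have opposite signs. So $\rho_k$ sends the generators of the disc to $U_{v_k}$ and $U_{w_k}^{-1}$, with $v_k\to au$ and $w_k\to bu$ for some vector $u$. The numbers $\lambda_k=\omega(v_k,w_k)$ tend to $0$, and are non-zero because $\rho_k$ is totally hyperbolic. Twist $\lfloor t/\lambda_k\rfloor$ times about the boundary of the disc, leaving $\rho_k$ unchanged outside. By \eqref{eq_disc}, the limit is an element of $\cZ$ in which $(a,b)$ is replaced by
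\[
(a\cosh t+b\sinh t,\ a\sinh t+b\cosh t).
\]
If $|a|\neq|b|$, one entry vanishes for some $t$. If $|a|=|b|$, both tend to $0$ as $t$ tends to one of $\pm\infty$. In either case an element of $\cZ$ kills a puncture, a contradiction.

(2) A side that is not large would be a twice-punctured disc with cyclic image, contrary to (1). Write $\rho_k(\gamma)=\exp(\epsilon_kY_k)$ with $\|Y_k\|=1$, $0<\epsilon_k\to0$ and $Y_k\to Y$. The group $H_t=\exp(tY)$ is hyperbolic or parabolic. Twisting $\lfloor t/\epsilon_k\rfloor$ times about $\gamma$ shows that $\cZ$ contains the representation equal to $\psi$ on $\Sigma_1$ and to $H_t\psi H_t^{-1}$ on $\Sigma_2$. So for $A\in\cS_1$, $B\in\cS_2$ and $B_t=H_tBH_t^{-1}$, the functions $h_\pm(t)=\tr(AB_t^{\pm1})$ avoid $(-2,2)$.

Suppose that $\psi(\pi_1(\Sigma_1))$ has limit set $\partial\HH$, so that its orbits there are dense. By Zariski density, choose $B\neq\mathrm I$ with no fixed point in common with the group $H_t$. Then choose $A\neq\mathrm I$ sharing a fixed point with some $B_{t_0}$. This gives $h_\pm(t_0)\geqslant2$.

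The elements $A$ and $B_t$ share a fixed point for only finitely many $t$. This happens exactly when $\tr[A,B_t]=2$, a condition on $h_+(t)$ alone, so $h_+$ is not constant. It is a linear combination of $1,t,t^2$ or of $1,\exp(\nu t),\exp(-\nu t)$, hence unbounded. Since $h_++h_-=\tr A\tr B$, one of $h_\pm$ is unbounded below. That function takes the value $0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem_polygon}
Fix a puncture $c$ and $\epsilon>0$. Some $\rho\in\cO$ is the holonomy of a cone structure in which the $\epsilon$-ball about $*$ contains a simple closed curve around $c$.
\end{lemma}

\begin{proof}
A \emph{cut system} consists of $2g$ simple loops at $*$ and $p$ simple \emph{legs}, one from $*$ to each puncture, that are disjoint away from $*$ and cut $\Sigma$ into a disc. This disc is a polygon $\Delta$ with paired sides and $p$ ideal vertices. Fix $o\in\HH$. For $\psi\in\cZ$, the \emph{size} of a loop $\gamma$ is $d(o,\psi(\gamma)o)$. The size of a leg is that of the peripheral loop running along it.

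Fix a small $h>0$. Among all pairs of an element $\psi\in\cZ$ and a cut system whose leg to $c$ has size at most $h$, choose one with the least total size. Such pairs exist because $\cZ$ is invariant under conjugation. The minimum is attained because there are finitely many cut systems up to homeomorphism, and the sizes bound the images of a generating set.

Lift $\Delta$ to the universal cover and map its boundary to $\HH\cup\partial\HH$ as follows. The vertex $\gamma\cdot*$ goes to $\psi(\gamma)o$, each ideal vertex goes to the fixed point of the corresponding parabolic, and sides go to geodesics. The loops are non-separating, so by Lemma \ref{lem_large} and admissibility no side has length zero. We show that the image is a simple polygon.

\smallskip
\emph{Step 1: no vertex is interior to a side, and no two sides cross.} Cutting $\Delta$ along a diagonal that separates two paired sides, and regluing along those sides, gives a new cut system. Let $y$ be a finite vertex. If $[a,b]$ is a finite side not ending at $y$, then one of the diagonals $ya$, $yb$ separates it from its partner or is that partner. If $[a,\xi)$ is an infinite side, the diagonal $y\xi$ can replace its leg. Minimality therefore gives, for the images in $\HH$:
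\begin{enumerate}[(a)]
\item $\max\{d(y,a),d(y,b)\}\geqslant d(a,b)$ for each finite side $[a,b]$;
\item $y$ is not in the open horoball centered at $\xi$ through $a$, for each infinite side $[a,\xi)$.
\end{enumerate}
So $y$ is not interior to a side. Suppose two sides cross transversally at $m$. Among their finite endpoints, let $y$ be one nearest to $m$. The strict triangle inequality through $m$ shows that $y$ violates (a) or (b) for the other side.

\smallskip
\emph{Step 2: the vertices have distinct images.} For ideal vertices, apply Lemma \ref{lem_twist}(1) to a neighborhood of the diagonal joining them. Suppose two finite vertices have the same image. Choose them, with a boundary arc $I$ between them, so that $I$ is minimal under inclusion. The diagonal joining them is a simple loop $\gamma$ whose image fixes a point of $\HH$, so $\psi$ kills it. Hence $\gamma$ is non-peripheral, and it is separating by Lemma \ref{lem_large}.

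The sides in $I$ are therefore paired with each other, by elements of $\Gamma_1=\psi(\pi_1(\Sigma_1))$, where $\Sigma_1$ is one side of $\gamma$. Since $\Sigma_1$ is large, $I$ has at least four sides and $\Gamma_1$ is non-elementary. By Step 1 and the minimality of $I$, the image of $I$ bounds a simple polygon $\Delta_1$. Gluing its sides gives a complete surface with at most one cone point. A geodesic segment that starts in $\Delta_1$ and misses the $\Gamma_1$-orbits of the vertices can be followed in this surface for its whole length. So $\Gamma_1\Delta_1$ is dense in $\HH$. On the other hand, $\Delta_1$ lies within bounded distance of the convex hull of the limit set of $\Gamma_1$, since its ideal vertices are parabolic fixed points. The limit set is thus $\partial\HH$, contrary to Lemma \ref{lem_twist}(2).

\smallskip
\emph{Step 3: the cone structure.} The image of $\partial\Delta$ bounds a simple polygon. Each side pairing preserves the orientation of $\HH$ and reverses that of the boundary, so gluing gives a cone structure with holonomy $\psi$.

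In the upper half-plane, place the two sides at $c$ as the vertical rays above $iH$ and $1+iH$. Here $H\to\infty$ as $h\to0$. By (b), all other sides have endpoints of height at most $H$. They do not cross the two rays, so they miss the strip between the rays above height $H+1$. Thus a horocycle around $c$ lies within distance $3/H$ of $*$, which is less than $\epsilon$ for small $h$.

Finally, in the Klein model the polygon is a simple Euclidean polygon whose vertices depend continuously on the representation. So the conclusion persists for $\rho\in\cO$ close to $\psi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_nokill}]
Apply Lemma \ref{lem_polygon} with $\epsilon=1/k$. We get cone structures $S_k$ with holonomies $\rho_k\in\cO$, normalized so that $*$ develops to $o$. All punctures therefore have the same sign, which we may take to be positive. By Lemma \ref{lem_area}, $\area(S_k)=2\pi e(\phi)$.

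Let $\BB_k(r)$ be the closed $r$-ball about $*$ in $S_k$, and let $L_k(r)$ be the length of its boundary, so that $\area\BB_k(r)=\int_0^rL_k$. The cut locus of $*$ is a geodesic graph whose number of edges is bounded in terms of $g$ and $p$. For all but finitely many $r$, the ball is bounded by disjoint simple curves made of circular arcs of radius $r$, with corners of angle less than $\pi$ on the outside. We use only such $r$. Up to isotopy and adding discs, the ball is a neighborhood of disjoint simple loops at $*$ of length at most $2r$, one dual to each edge of the cut locus that it meets.

For $r>1/k$, let $F_k(r)$ be the union of $\BB_k(r)$ with all complementary discs and once-punctured discs. It is a subsurface containing the puncture $c$. The systems of loops above have finitely many topological types. So if $r_k$ is bounded, we may change markings and assume that $F=F_k(r_k)$ is independent of $k$ and that $\rho_k|_{\pi_1(F)}$ converges. The limit is trivial if $r_k\to0$. In general it kills $c$, as one sees by using the sub-system of loops for a smaller radius between $1/k$ and $2/k$.

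\smallskip
\emph{Step 1: $a_k=\area\BB_k(1)$ tends to $0$.} Otherwise we may assume $a_k\geqslant2\eta>0$. As the total area is fixed, there are bounded radii $r_k\geqslant1$ with $L_k(r_k)\leqslant\eta$. Lemma \ref{lem_area} gives $e(F)\geqslant1$ for all $k$, which contradicts Lemma \ref{lem_local}.

\smallskip
\emph{Step 2: the outside of a small ball is Fuchsian.} Let $t_k=\max\{a_k^{1/3},2/k\}$, and choose $r_k\in[t_k,2t_k]$ with $L_k(r_k)\leqslant2a_k/t_k$. Then $r_k\to0$ and $L_k(r_k)\coth r_k\to0$. Put $F=F_k(r_k)$. A component $N$ of $\Sigma\setminus F$ has no cone point and has convex corners, so Gauss--Bonnet gives
\[
\area(N)\geqslant-2\pi\chi(N)-L_k(r_k)\coth r_k .
\]
By Lemma \ref{lem_area}, $e(N)\geqslant-\chi(N)$ for large $k$. If $F$ is a once-punctured disc, this shows that $\phi$ is Fuchsian. We assume that it is not, and derive a contradiction.

Since $\rho_k|_{\pi_1(F)}$ tends to the trivial representation, $F$ is not large. So $F$ is planar and $c$ is its only puncture. Moreover, no $N$ is an annulus. Otherwise $N$ and a pair of pants in $F$ would form a one-holed torus with $A\to\mathrm I$ and $BA^{-1}B^{-1}\to\mathrm I$, so $\tr[A,B]\to2$, contrary to Lemma \ref{lem_large}. Thus on each $N$, $\rho_k$ is the holonomy of a hyperbolic surface with geodesic boundary of length tending to $0$.

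\smallskip
\emph{Step 3: choice of a boundary curve.} Let $\alpha_1,\dots,\alpha_m,c$ be standard generators of $F$. Let $\xi_k$ be the fixed point of $P_k=\rho_k(c)$, and let $x\in\RR$ lie over it. Since $e(F)=0$ for large $k$, the product of the lifts $\widetilde{\rho_k(\alpha_i)}$ fixes $x$. So for some $\alpha=\alpha_i$, the hyperbolic element $A_k=\rho_k(\alpha)$ satisfies $\widetilde A_kx\leqslant x$.

By Bers' theorem, a finite-area hyperbolic surface with geodesic boundary has a pants decomposition with lengths bounded in terms of its area and boundary length (see \cite{parlier}). So outside $F$ there is a pair of pants $Q_k$ adjacent to $\alpha$, with bounded boundary lengths and $e(Q_k)=1$. Write $A_k^{-1},D_k,B_k$ for the images of its standard generators. If $x'$ is fixed by $\widetilde D_k$, then $\widetilde B_k\widetilde A_k^{-1}x'=x'+1$, and so $\widetilde A_kx'<x'$. Hence $\xi_k$ is either an endpoint of the axis of $A_k$, or on the same side of this axis as the fixed points of $D_k$. Let $E_k$ be the equidistant curve on that side along which $A_k$ has displacement $1$.

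\smallskip
\emph{Step 4: the contradiction.} There is a point $y_k\in E_k$ at which the displacement of $P_k$ is no larger than at $o$. If $A_k$ fixes $\xi_k$, this holds because $E_k$ enters every horoball centered at $\xi_k$. Otherwise it holds because the ray from $o$ to $\xi_k$ crosses $E_k$, since $d(o,A_ko)\to0$.

There is also a point $y_k'\in E_k$ at which $D_k$ has bounded displacement. Indeed, after conjugation $(A_k,D_k)$ converges to the holonomy $(A,D)$ of a pair of pants with $A$ parabolic. The axis of $A_k$ shrinks to the fixed point of $A$, which $D$ does not fix, so $E_k$ converges to a horocycle.

Dehn twisting about $\alpha$ replaces $D_k$ by $A_k^jD_kA_k^{-j}$ and $y_k'$ by $A_k^jy_k'$. So we can arrange $d(y_k,y_k')\leqslant1$. Conjugate so that $y_k=o$. Then $A_k$ and $D_k$ are bounded and $P_k\to\mathrm I$. These three elements generate the image of the four-holed sphere formed by $Q_k$ and the pair of pants $\langle\alpha,c\rangle$ in $F$. This four-holed sphere has $e=1+0$, which contradicts Lemma \ref{lem_local}.
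\end{proof}

This completes the proof of Theorem \ref{thm_main}.

\subsection{Proof of Theorem \ref{thm_lengths}: the sharp lower bound}\label{pf_lengths}

After a reflection, the exceptional puncture $c$ is negative. The first lemma kills $c$ at a geometric rate without changing the marking of $\overline\Sigma$.

\begin{lemma}\label{lem_contract}
There is a convergent sequence $\rho_k=\rho_0\circ f_1\circ\dots\circ f_k$ in $\cO$ with $\rho_k(c)=U_{v_k}^{-1}$ and $|v_k|\leqslant2^{-k}$. Each $f_k$ has the form $f_w$ or $f_w\circ T^j$, where the push $f_w$ and the Dehn twist $T$ come from a finite list, and $T$ twists about a twice-punctured disc containing $c$.
\end{lemma}

\begin{proof}
By Propositions \ref{prop_kill} and \ref{prop_nokill}, some $\psi\in\cZ$ kills $c$. By Theorem \ref{thm_max}, it is the holonomy of a finite-area hyperbolic metric on $\overline\Sigma$. Fix a unit vector $u$. Consider $\rho\in\cO$ close to $\psi$, with $\rho(c)=U_v^{-1}$ and $[v]$ close to $[u]$. We find a map of the stated form that at least halves $|v|$ and moves $\rho$ by $O(|v|^2)$.

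If $[u]$ is not a parabolic fixed point of $\psi$, a geodesic ray towards it returns to a compact part of $\overline\Sigma$ at arbitrarily large times. So $|\psi(w)u|<1/4$ for some $w$, and $f_w$ works by \eqref{eq_push}.

Otherwise choose $w$ so that $\psi(w)u$ is fixed by $\psi(c')$, where $c',c$ are standard generators of a twice-punctured disc. Then $\rho\circ f_w$ sends them to $U_{u'}$ and $U_{v'}^{-1}$, with $|u'|$ bounded above and below and $|v'|=O(|v|)$. The number $\lambda=\omega(u',v')$ is non-zero by total hyperbolicity. We can make $|\lambda|/|v|$ as small as we like by shrinking the neighborhoods of $\psi$ and $[u]$. Choose an integer $j$ with $v'+j\lambda u'=O(\lambda)$, so that $j\lambda=O(|v|)$. By \eqref{eq_disc}, the $j$-th power of the twist about the disc replaces $v'$ by $v'+j\lambda u'+O(|v|^2)$ and $u'$ by $u'+O(|v|^2)$. It changes nothing outside the disc, so $f_w\circ T^j$ works.

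Finitely many of these neighborhoods cover the circle of directions. If $\rho_0$ is close enough to $\psi$, the total movement is small and summable, so the process can be repeated indefinitely and converges.
\end{proof}

The second lemma is a convexity property. Let $\rho\in\cO$, and let $X\subset\Sigma$ be a four-holed sphere having $c$ as a hole. Each non-peripheral simple closed curve $\kappa$ of $X$ bounds a pair of pants with $c$ and one other hole $\alpha$. Put $r(\kappa)=|\tr\rho(\kappa)|/|\tr\rho(\alpha)|$.

\begin{lemma}\label{lem_convex}
If $\kappa$ and $\kappa'$ are not isotopic, then $r(\kappa)r(\kappa')\geqslant1$.
\end{lemma}

\begin{proof}
The curves of $X$ are the vertices of the Farey tessellation. Let $\alpha_1,\alpha_2,\alpha_3,c$ be standard generators, with images $A_1,A_2,A_3,U_v^{-1}$, and let $a_i=\tr A_i\geqslant2$. The curves $\alpha_ic$ form a Farey triangle. By Proposition \ref{prop_exc}, a pair of pants in $X$ has $e=0$ if it contains $c$ and $e=1$ otherwise. So $A_1A_2A_3U_v^{-1}=-\mathrm I$, and $t_i=\tr(A_iU_v^{-1})\geqslant2$.

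In the variables $x_i=t_i-a_i=q_{A_i}(v)$, Fricke's trace relation for the four-holed sphere (see \cite{goldman_ergodic}) reads
\[
x_1^2+x_2^2+x_3^2=a_1x_2x_3+a_2x_3x_1+a_3x_1x_2+x_1x_2x_3 .
\]
It holds for every Farey triangle. Passing to an adjacent triangle replaces one variable, say $x_1$, by the other root $x_1'$:
\begin{equation}\label{eq_vieta}
x_1+x_1'=x_2x_3+a_2x_3+a_3x_2=t_2t_3-a_2a_3,\qquad x_1x_1'=x_2^2+x_3^2-a_1x_2x_3 .
\end{equation}
Since $\langle A_1,A_2\rangle$ has $e=1$, the map $\widetilde A_1\widetilde A_2$ moves every point of $\RR$ forward. Hence $x_1$ and $x_2$ are not both $\leqslant0$. The same holds for the two ends of any Farey edge.

We may assume $r(\kappa)<1$, and label the variables so that $\kappa$ has value $x_1<0$. Then each triangle at $\kappa$ has $x_2,x_3>0$. By \eqref{eq_vieta} and its permutations,
\begin{gather*}
t_1t_2-a_1a_2=x_3+x_3'>0,\qquad t_1t_3-a_1a_3=x_2+x_2'>0,\\
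t_1t_1'-a_1^2=x_2^2+x_3^2+a_1(a_2x_3+a_3x_2)>0 .
\end{gather*}
This proves the lemma when $\kappa'$ is a vertex of a triangle $(x_1',x_2,x_3)$. In such a triangle all values are positive and the newest one, $x_1'$, is the largest. By \eqref{eq_vieta}, each further step away from $\kappa$ replaces one of the two older values by a value larger than all three. So each of the three ratios $t_i/a_i$ can only increase, and the lemma holds for every $\kappa'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lengths}]
The statement is invariant under change of marking, so we may assume $\phi=\rho_0$ in Lemma \ref{lem_contract}. The limit of the $\rho_k$ kills $c$. It induces a representation $\overline\phi$ of $\pi_1(\overline\Sigma)$, which is Fuchsian and type-preserving by Theorem \ref{thm_max}.

Extend $\overline\gamma$ to a pants decomposition of $\overline\Sigma$. A \emph{lift} is an isotopy class of multicurves on $\Sigma$ that is isotopic to this decomposition in $\overline\Sigma$. The puncture $c$ lies in a complementary four-holed sphere $X$ of the lift. A \emph{move} replaces a boundary curve $\alpha$ of $X$ by a curve $\kappa\subset X$ that bounds a pair of pants with $\alpha$ and $c$. It multiplies the absolute trace of that curve by $r(\kappa)$. Any two lifts are joined by moves, because a generic isotopy crosses the puncture finitely often. Let $d$ be the resulting distance.

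Fix a lift $\cP$ and two distinct curves $\kappa,\kappa'$ of its four-holed sphere. For $\rho_k$, \eqref{eq_trace} gives $r(\kappa),r(\kappa')\leqslant1+C4^{-k}$, with $C$ independent of $k$. By Lemma \ref{lem_convex}, every move from $\cP$ has ratio at least $(1+C4^{-k})^{-1}$. Along a shortest path of moves the ratios do not decrease, by Lemma \ref{lem_convex} applied to the backward and forward moves at each lift. So if $\gamma\in\cP$ and $\gamma'\in\cP'$ correspond to $\overline\gamma$, then
\begin{equation}\label{eq_lower}
|\tr\rho_k(\gamma')|\geqslant(1+C4^{-k})^{-d(\cP,\cP')}\,|\tr\rho_k(\gamma)| .
\end{equation}

Let $G_k=f_1\circ\dots\circ f_k$. Each twist $T$ in Lemma \ref{lem_contract} fixes some lift, namely one disjoint from its disc. So each $f_k$ moves $\cP$ a bounded distance, and $d(\cP,G_k^{-1}\cP')=O(k)$ for fixed $\cP'$. Applying \eqref{eq_lower} to $G_k^{-1}\cP'$ and letting $k\to\infty$ gives $|\tr\phi(\gamma')|\geqslant|\tr\overline\phi(\overline\gamma)|$. Every curve $\gamma'$ in the infimum belongs to some lift. Finally, $|\tr\phi(G_k\gamma)|=|\tr\rho_k(\gamma)|$ tends to $|\tr\overline\phi(\overline\gamma)|$, so the bound is sharp.
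\end{proof}

\subsection{Proof of Corollary \ref{cor_ergodic}}\label{pf_cor}

\begin{proof}
(1) Fuchsian and exceptional invariants give equality in \eqref{eq_MW}. So by Theorem \ref{thm_main}, no class in $\Mns$ is totally hyperbolic. The theorem of Joshi and Ryu stated in the introduction then gives ergodicity on all of $\Mns$.

(2) We may assume that the exceptional puncture is negative. Let $\sys(\phi)$ be the infimum of $|\tr\phi(\gamma)|$ over the simple closed curves that are non-trivial and non-peripheral in $\overline\Sigma$. Such curves exist because $\Sigma\neq\Sigma_{0,4}$. The function $\sys$ is upper semicontinuous and $\mcg$-invariant. By Theorem \ref{thm_lengths}, $\sys(\phi)>2$ when $\phi$ is totally hyperbolic, hence almost everywhere by Ryu's theorem. If the action were ergodic, $\sys$ would equal a constant $\sigma>2$ almost everywhere.

Take a Fuchsian type-preserving representation of $\pi_1(\overline\Sigma)$ with positive Euler class that sends a non-peripheral simple closed curve to an element $A$ with $\tr A<\sigma$. Let $P$ be a negative parabolic sharing a fixed point with $A$, so that $AP$ is conjugate to $A$. Cut $\overline\Sigma$ along the curve and insert a once-punctured annulus with standard generators $A,P,(AP)^{-1}$. The inserted piece is reducible, so it has $e=0$, and the result lies in $\Mns$. The open set $\{\sys<\sigma\}$ is therefore non-empty and has positive measure, a contradiction.
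\end{proof}

\end{document}
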